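\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\K}{\mathbb{K}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
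\newcommand{\bom}{\boldsymbol{\omega}}
\newcommand{\bxi}{\boldsymbol{\xi}}

\begin{document}

\title[The maximum of short sums in almost all intervals]{The maximum of short Kloosterman sums and other character sums in almost all intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the largest partial sum of a whole family of trace functions modulo a prime $p$ over a very short interval. We prove that for all but $p^{1+\eps}/H$ values of $x$, every incomplete Kloosterman sum over $(x,x+H]$ is at most $Hp^{-\delta}$, where $\delta>0$ depends only on $\eps$. This gives a power saving, uniform in the parameters, on almost all intervals whose length is an arbitrarily small power of $p$. The same holds simultaneously for all mixed character sums with prescribed singularities, although these families are too large for the method of moments. Raising the exponent of $H$ in our bound would break the P\'olya--Vinogradov barrier for every interval. The proof rests on an incidence theorem over $\F$ with an exact main term, which we obtain by polynomial interpolation.
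\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and let $\ph:\mathbb{Z}\to\mathbb{C}$ be bounded. For integers $x$ and $1\le H\le p$ we put
$$\M(\ph;x,H):=\max_{0\le y\le H}\Big|\sum_{x<n\le x+y}\ph(n)\Big|,\qquad \M(\ph):=\M(\ph;0,p).$$
Many arithmetic questions come down to showing that $\M(\ph;x,H)$ is much smaller than $H$. Write $e(z)=\exp(2\pi iz)$ and $e_p(z)=e(z/p)$. If $\ph$ is $p$-periodic, the P\'olya--Vinogradov inequality gives
\begin{equation}\label{PV}
\M(\ph;x,H)\ll\|\widehat\ph\|_\infty\sqrt p\log p,\quad\text{where}\quad \widehat\ph(n)=\frac1{\sqrt p}\sum_{y\in\F}\ph(y)e_p(ny).
\end{equation}
This is trivial for $H\le\sqrt p\log p$. Fouvry, Kowalski, Michel, Raju, Rivat and Soundararajan \cite{FKMRRS} removed the logarithm from this threshold.

The basic example is the family of incomplete Kloosterman sums, attached to
$$\ph_{(a,b)}(n)=e_p(an+b\overline n),\qquad (a,b)\in\F\times\F^\times,$$
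where $n\overline n\equiv1\pmod p$ and $\ph_{(a,b)}(n)=0$ if $p\mid n$. Hooley's Hypothesis $R^*$ \cite{Ho} predicts square-root cancellation well below $H=\sqrt p$, and Sawin and Shusterman \cite{SS} recently proved a function field version of it. Over the integers there is no analogue of the theorem of Burgess \cite{Bu}. For very short intervals starting at the origin, Karatsuba's method saves a power of a logarithm (see Korolev \cite{Ko}). For instance, Bourgain and Garaev \cite{BG} proved that
$$\max_{b\ne0}\Big|\sum_{n\le H}e_p(b\overline n)\Big|\ll H\,\frac{(\log\log p)^3\log p}{(\log H)^{3/2}}.$$

Much more is known for a typical member of the family. Following work of Kowalski and Sawin \cite{KS} and Lamzouri \cite{La}, Autissier, Bonolis and Lamzouri \cite{ABL} showed that $\M(\ph_{(a,b)})>V\sqrt p$ for a proportion $\exp(-\exp(\pi V/2+O(1)))$ of the pairs $(a,b)$, in a wide range of $V$. Lebreton \cite{Leb} has since refined this estimate. Since pointwise bounds for short sums are lacking, the argument of \cite{ABL} controls the maximum over all short intervals, on average over the family.

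In this paper we reverse these roles, and take the maximum over the family for a typical interval. The method of moments does not reach this problem. For a single $\ph$, high moments and Weil's bound leave about $\sqrt p$ exceptional values of $x$ (see \cite{DE,PG} for this method), and there are $p-1$ values of $b$ to consider. Even full square-root cancellation in the sum over $(x,b)$ leaves about $p$ exceptional pairs, enough for one at every $x$. A special case of our main theorem is the following.

\begin{cor}\label{Kloo}
For every $0<\eps<1$ there is a $\delta>0$ with the following property. If $p$ is a large prime and $1\le H\le p$, then
$$\max_{(a,b)\in\F\times\F^\times}\M(\ph_{(a,b)};x,H)\le Hp^{-\delta}$$
for all but at most $p^{1+\eps}/H$ integers $0\le x<p$.
\end{cor}

When $H$ is a small power of $p$, we know of no earlier result giving such a bound even for one value of $x$.

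\subsection{A general result for mixed character sums}
Let $d\ge1$. Let $D\in\F[X]$ be monic with $1\le\deg D\le d$, and let $\pi_1,\dots,\pi_s$ be its distinct monic irreducible factors. We denote by $\mathcal F_D$ the family of all functions
\begin{equation}\label{family}
\ph(n)=e_p\Big(\frac{f(n)}{D(n)}\Big)\chi_1(\pi_1(n))\cdots\chi_s(\pi_s(n))\,e(g(n)),
\end{equation}
with $\ph(n)=0$ if $D(n)=0$ in $\F$. Here $f\in\F[X]$ has degree less than $\deg D$, the $\chi_i$ are characters of $\F^\times$, and $g\in\mathbb R[X]$ has degree at most $d$. We exclude only the case where $f=0$ and all the $\chi_i$ are trivial.

\begin{thm}\label{Main}
Let $d\ge1$ and $0<\eps<1$. There exist $\delta>0$ and $p_0$, depending only on $d$ and $\eps$, such that for all primes $p\ge p_0$, all $D$ as above and all integers $1\le H\le p$,
$$\Big|\Big\{0\le x<p:\ \sup_{\ph\in\mathcal F_D}\M(\ph;x,H)>Hp^{-\delta}\Big\}\Big|\le\frac{p^{1+\eps}}{H}.$$
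\end{thm}

Corollary \ref{Kloo} is the case $D=X$.

\begin{rem}
Plancherel's formula gives a bound of this size for a single sum. The theorem says that the supremum over the whole family costs essentially nothing, however many parameters it has. For $\ph_{(a,b)}$ one might try to improve on the method of moments by using the dilations $n\mapsto un$, which permute the family. A general $\mathcal F_D$ has no such symmetry, and we use none.
\end{rem}

\begin{rem}
If $\M(\ph;x,H)>2Hp^{-\delta}$, then $x+j$ is exceptional for all $0\le j\le Hp^{-\delta}$. So Theorem \ref{Main} gives a power saving on every interval when $H>p^{1/2+\eps}$, which is the P\'olya--Vinogradov range. For the same reason, a bound $p^{1+\eps}/H^{1+c}$ with a fixed $c>0$ would give a power saving on every interval of length $p^{1/2-c'}$, for some $c'>0$. We do not prove this. We are also far from square-root cancellation, since our proof gives $\delta=\exp(-O(d/\eps))$.
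\end{rem}

Our first application concerns sums of reciprocals. For an arbitrary interval $I$ with $|I|<\sqrt p$, Bourgain and Garaev \cite{BG} showed that sums of $\ell$ reciprocals of elements of $I$ take at least $|I|^{2\ell/(\ell+1)+o(1)}$ values, and $|I|^{\ell+o(1)}$ values if $|I|<p^{c/\ell^2}$. For almost all intervals we obtain an asymptotic formula in every residue class.

\begin{cor}\label{Waring}
Let $r\ge1$ and $0<\eps<1$. There exists $\ell=\ell(r,\eps)$ such that, for $p$ large and $p^\eps\le H\le p$, all but at most $p^{1+\eps}/H$ integers $0\le x<p$ have the following property. For every $c_0\in\F^\times$ and $c_1,\dots,c_r\in\F$, the system
$$n_1\cdots n_\ell\equiv c_0,\qquad \overline{n}_1^{\,j}+\dots+\overline{n}_\ell^{\,j}\equiv c_j\pmod p\quad(1\le j\le r)$$
has $(1+O_{r,\eps}(p^{-\eps}))H^\ell/p^{r+1}$ solutions with $n_1,\dots,n_\ell\in(x,x+H]$.
\end{cor}

The second application concerns the question, raised in \cite{ABL}, of whether \eqref{PV} can be sharp for some member of a family of trace functions.

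\begin{cor}\label{Fourier}
Let $d\ge1$ and $0<\eps<1$. There exists $\delta>0$ such that, for $p$ large and $D$ as above, all but at most $4p^{1-\eps/2}$ elements $a\in\F$ have the following property. For every $\ph\in\mathcal F_D$ with $g=0$ and every interval $I$ of at most $p$ integers,
$$\sum_{n\in I}\widehat\ph(n)e_p(an)\ll\sqrt p\,\log\Big(1+\frac{|I|}{p^{1-\eps}}\Big)+p^{1/2-\delta},$$
with an absolute implied constant.
\end{cor}

Letting $\eps$ tend slowly to $0$, we see that for all but $o(p)$ values of $a$, all the partial sums of all the functions $n\mapsto\mathrm{Kl}_p(n,b)e_p(an)$ are $o(\sqrt p\log p)$. Here $b\ne0$ and $\mathrm{Kl}_p(n,b)=\widehat\ph_{(0,b)}(n)$ is the normalized Kloosterman sum. The same holds for the functions $\chi(n)e_p(an)$ with $\chi$ non-trivial. The corollary does not apply to $\M(\ph_{(a,b)})$ itself, whose maximal order remains unknown.

\subsection{An incidence theorem with an exact main term}
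We deduce Theorem \ref{Main} from a statement in which characters are replaced by arbitrary sets. Let $t\ge1$, $\kappa\ge3$, $k=\kappa t$ and $\bz=(z_1,\dots,z_k)$. Let $\bF=(F_1,\dots,F_t)\in\F(X,\bz)^t$, and let $E_0\in\F[X,\bz]$ be monic in $X$. We suppose that $E_0$ and the $E_0F_l$ are polynomials of total degree at most $n_0$. Each $\bb\in\F^k$ then defines a curve $x\mapsto(x,\bF(x,\bb))$. Put
$$E=E_0^{2t+1}\det\big(\partial F_l/\partial z_j\big)_{1\le l,j\le t},$$
which is a polynomial divisible by $E_0$. Let $\tau=1/X$, $\cO=\F[[\tau]]$ and $\K=\F((\tau))$. We write $O(\tau^n)$ for an element of $\tau^n\F[\bz][[\tau]]$, or a vector of such elements.

\smallskip
\textbf{Assumption 1. Triangular expansion at infinity}

There is an invertible affine transformation $\T$ of $\K^t$ such that
$$\T\bF(X,\bz)=\sum_{j=1}^k\tau^jw_j(\bz)\bv_j+O(\tau^{k+1}).$$
Here $\bv_{it+1},\dots,\bv_{it+t}$ is a basis of $\cO^t$ for each $0\le i<\kappa$. Each $w_j\in\F[\bz]$ has degree at most $n_0$, and $w_j-\lambda_jz_j\in\F[z_1,\dots,z_{j-1}]$ for some $\lambda_j\in\F^\times$.

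\smallskip
\textbf{Assumption 2. Irreducibility}

The variety $\V\subset\mathbb A^{k+1}$ defined by
$$E(X,\bz)E(X^p,\bz)\ne0,\qquad F_l(X,\bz)^p=F_l(X^p,\bz)\quad(1\le l\le t)$$
is geometrically irreducible.

\begin{thm}\label{Inc}
Suppose that $\bF$ satisfies Assumptions 1 and 2. Let $A\subset\F$ be non-empty, and let $S_x\subset\F^t$ be an arbitrary set for each $x\in A$. Put
$$\beta=\frac1{|A|}\sum_{x\in A}\frac{|S_x|}{p^t},\qquad \alpha(\bb)=\frac{|\{x\in A:E_0(x,\bb)\ne0,\ \bF(x,\bb)\in S_x\}|}{|A|}.$$
Let $B=B_1\times\dots\times B_k$, where each $B_j\subset\F$ has $H$ elements. Let $0<\theta\le1$ and $\rho=p/(\theta^2|A|H)$. Then
$$\frac{|\{\bb\in B:\alpha(\bb)\ge\beta+\theta\}|}{|B|}\ll_{k,n_0}\rho+p\rho^{\kappa-1}.$$
\end{thm}

The proof uses an auxiliary function with zeros of high order, as in Stepanov's method and in the decoding algorithm of Guruswami and Sudan \cite{GS}. Letting this function depend on the parameters of the curve is an idea from recent work. It is the slope variable in the proofs by Lewko \cite{Lew} and by Miao and Xie \cite{MX} of the Szemer\'edi--Trotter theorem over $\F$ (see \cite{LQH} for plane curves). It is also the method of hidden derivatives of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ}.

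A large character sum only gives an excess $\theta$ which is much smaller than $\beta$. We therefore cannot lose any constant factor in the main term, and we must allow curves with many parameters. Two new ingredients make this possible: an elimination argument on $\V$, and a zero estimate for polynomials whose degree in some of the variables is as large as $p-1$.

The paper is organized as follows. Section \ref{SecKey} reduces Theorem \ref{Inc} to three propositions, which are proved in sections \ref{SecAux}, \ref{SecElim} and \ref{SecZero}. In section \ref{SecCurves} we attach curves to $\mathcal F_D$ and verify the two assumptions. Theorem \ref{Main} is proved in section \ref{SecMain}, and Corollaries \ref{Waring} and \ref{Fourier} in section \ref{SecApp}.

\section{Proof of Theorem \ref{Inc}: Main ideas and key ingredients}\label{SecKey}

In sections \ref{SecKey} to \ref{SecZero} we keep the hypotheses of Theorem \ref{Inc}, and all constants depend only on $k$ and $n_0$.

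For $0\le i<\kappa$, let $\Lambda_i$ be the $\cO$-module with basis $\tau^j\bv_j$, $it<j\le it+t$. By Assumption 1,
\begin{equation}\label{lattices}
\tau^{it+t}\cO^t\subset\Lambda_i\subset\tau^{it+1}\cO^t.
\end{equation}
Let $\bb\in\F^k$. In the given basis of $\Lambda_0$, the Jacobian matrix of $\T\bF$ with respect to $z_1,\dots,z_t$ at $\bz=\bb$ is triangular modulo $\tau$, with diagonal entries $\lambda_1,\dots,\lambda_t$. Hence $E(X,\bb)$ is a non-zero polynomial. Since $F_l(X,\bb)^p=F_l(X^p,\bb)$, it follows that $(X,\bb)$ is an $\F(X)$-point of $\V$.

By Assumption 2, the coordinate ring of $\V$ over $\F$ is thus a domain containing $\F[X]$. Let $\A$ be the domain obtained from it by inverting the non-zero elements of $\F[X]$. Each $\bb\in\F^k$ gives a homomorphism $Q\mapsto Q(X,\bb)$ from $\A$ to $\F(X)$. Put $u=1/E(X,\bz)$ and $u^*=1/E(X^p,\bz)$. Let $W_m\subset\A$ be the $\F(X)$-span of the products
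\begin{equation}\label{Wm}
F_1^{i_1}\cdots F_t^{i_t}M\qquad(0\le i_l<p),
\end{equation}
where $M$ is a monomial of degree at most $m$ in $\bz,u,u^*$.

The first step captures the curves that have too many incidences.

\begin{pro}\label{Aux}
If $\rho$ is smaller than a suitable constant, there exist an integer $1\le m\ll\rho H$ and a non-zero $Q\in W_m$ such that $Q(X,\bb)=0$ for all $\bb\in B$ with $\alpha(\bb)\ge\beta+\theta$, apart from $O(H^{k-1})$ exceptions.
\end{pro}

The second step removes $t$ variables, so that the arguments which remain are algebraically independent as rational functions of $\bz$. Write $\bY=(Y_1,\dots,Y_t)$, $\bz'=(z_1,\dots,z_{k-t})$ and $\bb'=(b_1,\dots,b_{k-t})$.

\begin{pro}\label{Elim}
Let $m\ge1$ and let $Q\in W_m$ be non-zero. There is a non-zero $P\in\F(X)[\bY,\bz']$, of total degree less than $p$ in $\bY$ and $O(m)$ in $\bz'$, such that $P(\bF(X,\bb),\bb')=0$ for every $\bb\in\F^k$ with $Q(X,\bb)=0$.
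\end{pro}

As a function of $\bz$, $P(\bF,\bz')$ may have degree about $p$, so the Schwartz--Zippel lemma says nothing about its zeros in $B$. The third step replaces that lemma.

\begin{pro}\label{Zero}
Let $m\ge1$, and let $P\in\K[\bY,\bz']$ be non-zero, of total degree less than $p$ in $\bY$ and at most $m$ in $\bz'$. The proportion of $\bb\in B$ with $P(\bF(X,\bb),\bb')=0$ is
$$\ll\frac mH+p\Big(\frac mH\Big)^{\kappa-1}.$$
\end{pro}

\begin{proof}[Proof of Theorem \ref{Inc}]
The result is trivial unless $\rho$ is small. In that case we apply the three propositions in turn. The exceptions in Proposition \ref{Aux} contribute $O(1/H)$, which is acceptable because $\rho\ge1/H$.
\end{proof}

\section{Constructing the auxiliary function: Proof of Proposition \ref{Aux}}\label{SecAux}

Let $R=\F[X,\bz,u]$. The morphism $(X,\bz)\mapsto(X,\bF)$ is smooth on $\{E\ne0\}$. Hence $S=\F[X,\bY]$ embeds in $R$ by $Y_l\mapsto F_l$, and the rings
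$$R_{x,\by}=R/(X-x,F_1-y_1,\dots,F_t-y_t),\qquad(x,\by)\in\F\times\F^t,$$
are reduced. We first record that almost all of them have the same Hilbert function.

\begin{lem}\label{Grobner}
There exist a non-zero $\Delta\in S$ of degree $O(1)$ and a set $\N$ of monomials in $\bz,u$ with the following properties. Let $\N_m$ be the set of elements of $\N$ of degree at most $m$.
\begin{itemize}
\item[(i)] If $\Delta(x,\by)\ne0$, then $\N$ is an $\F$-basis of $R_{x,\by}$, and $\N_m$ spans the image of the polynomials of degree at most $m$ in $\bz,u$.
\item[(ii)] For $m\ge1$ and $0\le j\le m$ we have $1\le|\N_{m+j}|\le(1+O(j/m))|\N_m|$.
\end{itemize}
\end{lem}

\begin{proof}
We have $R=S[\bz,U]/\mathfrak a$, where $\mathfrak a$ is generated by $UE-1$ and the $E_0Y_l-E_0F_l$. Over the fraction field of $S$, take the reduced Gr\"obner basis of $\mathfrak a$ for the graded lexicographic order. Let $\N$ be the set of standard monomials.

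Over any field, the degrees of the elements of a reduced Gr\"obner basis are bounded in terms of the number of variables and the degrees of the generators \cite{Du}. Moreover, an element of bounded degree of the ideal is a combination of the generators with multipliers of bounded degree \cite{He}. Each element of our basis is therefore determined by a linear system of bounded size, whose entries are elements of $S$ of bounded degree. By Cramer's rule, the coefficients of the basis have a common denominator $\Delta$ of bounded degree.

As $R$ is a domain containing $S$, the elements of the basis vanish in $R[1/\Delta]$. The division algorithm then shows that $R[1/\Delta]$ is free over $S[1/\Delta]$ with basis $\N$, and that every monomial of degree at most $m$ lies in the span of $\N_m$. Specializing gives (i).

There are only $O(1)$ possibilities for the initial ideal. For each of them $|\N_m|$ is positive, non-decreasing, and equal to a polynomial in $m$ for large $m$. This gives (ii).
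\end{proof}

Let $c_1=\deg\Delta$ and suppose that $p>c_1$. We look for $Q$ of the form
\begin{equation}\label{Qform}
Q=\sum_{M\in\N_m}q_M(X,\bF)M,\qquad q_M\in S,\quad\deg_Xq_M<N,\quad\deg_{Y_l}q_M<p-c_1.
\end{equation}
This is an element of $R$, and its image in $\A$ lies in $W_m$.

\begin{lem}\label{nonzero}
If the $q_M$ are not all zero, then $Q\ne0$ in $\A$.
\end{lem}

\begin{proof}
Choose $x\in\F$ with $\Delta(x,\bY)\ne0$. After dividing the $q_M$ by a common power of $X-x$, we may assume that $q_M(x,\bY)\ne0$ for some $M$. The product $\Delta(x,\bY)q_M(x,\bY)$ has degree less than $p$ in each variable, so it does not vanish at some $\by\in\F^t$. By Lemma \ref{Grobner}, $Q$ is non-zero in the reduced ring $R_{x,\by}$. So there is a point $\bz$, over the algebraic closure of $\F$, with $E(x,\bz)\ne0$, $\bF(x,\bz)=\by$ and $Q(x,\bz)\ne0$. Since $x^p=x$ and $y_l^p=y_l$, the point $(x,\bz)$ lies on $\V$.
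\end{proof}

The next lemma is the reason why no constant factor is lost.

\begin{lem}\label{cost}
There is a positive integer $c_2=O(1)$ with the following property. Let $\mu\ge1$ and $\Delta(x,\by)\ne0$. There are at most $\mu|\N_{m+c_2\mu}|$ homogeneous linear conditions on the coefficients of the $q_M$ which force $Q(X,\bb)$ to vanish to order at least $\mu$ at $X=x$, for every $\bb\in\F^k$ with $E(x,\bb)\ne0$ and $\bF(x,\bb)=\by$.
\end{lem}

\begin{proof}
Consider the homomorphism $R\to R_{x,\by}[[T]]$ given by $X\mapsto x+T$, $\bz\mapsto\bz$ and
$$u\mapsto u\sum_{n\ge0}u^n\big(E(x,\bz)-E(x+T,\bz)\big)^n.$$
Say that a series has \emph{type $n$} if, for every $i$, its coefficient of $T^i$ is represented by a polynomial of degree at most $n+c_2i$ in $\bz,u$. Types add under multiplication.

In the images of $u$ and $F_l$, the coefficient of $T^i$ has degree $O(1+i)$. The constant term of the image of $F_l$ is the scalar $y_l$. Thus, if $c_2$ is large enough, the images of $X$ and $F_l$ have type $0$, and those of $z_j$ and $u$ have type $1$. So the image of $Q$ has type $m$, whatever the powers of the $F_l$ in \eqref{Qform}.

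By Lemma \ref{Grobner}, the vanishing of this image modulo $T^\mu$ amounts to at most $\mu|\N_{m+c_2\mu}|$ linear conditions. Evaluating its coefficients at $\bb$ gives the Taylor series of $Q(X,\bb)$ at $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Aux}]
For large constants $C_1$ and $C_2$, put
$$\mu=\Big\lceil\frac{C_1p}{\theta|A|}\Big\rceil,\qquad m=\Big\lceil\frac{C_2\mu}{\theta}\Big\rceil,\qquad N=\big\lceil(\beta+\theta/4)|A|\mu\big\rceil.$$
Then $m\ll\rho H$. By Lemma \ref{Grobner} we can choose $C_2$ so that $|\N_{m+c_2\mu}|\le(1+\theta/10)|\N_m|$. Note that
\begin{equation}\label{large}
\theta p\ge\theta|A|\ge1/\rho.
\end{equation}
So for $\rho$ small we have $m\le p$, $p>c_1$ and $(p-c_1)^t\ge(1-\theta/10)p^t$.

Impose the conditions of Lemma \ref{cost} at every $(x,\by)$ with $x\in A$, $\by\in S_x$ and $\Delta(x,\by)\ne0$. The number of conditions is at most
$$\beta(1+\theta/10)\,|A|\mu p^t|\N_m|,$$
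while the number of unknowns in \eqref{Qform} is at least
$$(\beta+\theta/4)(1-\theta/10)\,|A|\mu p^t|\N_m|.$$
The second number is larger, because $\theta/4>\beta\theta/5+\theta^2/40$. Hence there is a non-trivial solution, and $Q\ne0$ in $\A$ by Lemma \ref{nonzero}.

The rational function $\Delta(X,\bF(X,\bz))$ is non-zero and has bounded degree. By the Schwartz--Zippel lemma, $\Delta(X,\bF(X,\bb))$ vanishes identically for only $O(H^{k-1})$ elements $\bb\in B$. Let $\bb$ be any other element with $\alpha(\bb)\ge\beta+\theta$. Only $O(1)$ values of $x$ satisfy $E(x,\bb)=0$ or $\Delta(x,\bF(x,\bb))=0$. By \eqref{large}, the number of zeros of $Q(X,\bb)$, counted with multiplicity, is then at least
$$(\beta+\theta/2)|A|\mu\ge N-1+C_1p/4.$$
On the other hand, $E_0(X,\bb)^{tp}E(X,\bb)^mQ(X,\bb)$ is a polynomial of degree at most $N+O(p)$, where the implied constant does not depend on $C_1$. If $C_1$ is large enough, this forces $Q(X,\bb)=0$.
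\end{proof}

\section{Eliminating variables: Proof of Proposition \ref{Elim}}\label{SecElim}

In $\A$ we have $F_l^p=F_l(X^p,\bz)$, and the right hand side is a polynomial of bounded degree in $\bz,u^*$ over $\F(X)$. So there is a positive integer $c_3=O(1)$ such that
\begin{equation}\label{mult}
W_mW_n\subset W_{m+n+c_3}.
\end{equation}

\begin{lem}\label{dimW}
For $1\le n\le p$ we have $\dim_{\F(X)}W_n\ll p^tn^{k-t}$.
\end{lem}

\begin{proof}
It suffices to bound the dimension of the span of the products \eqref{Wm} in the ring $\F(X)[\bz,u,u^*]$, which maps onto $\A$. The $t+k+2$ elements $F_l,z_j,u,u^*$ are rational functions of bounded degree in the $k$ variables $\bz$. By counting dimensions, any $k+1$ of them satisfy a non-zero polynomial relation over $\F(X)$ of degree at most $c_4=O(1)$.

Give the $F_l$ weight $1/p$ and the other elements weight $1/n$, and choose a monomial order refining the weight. Modulo the ideal of all relations, each product \eqref{Wm} is a combination of standard monomials of weight at most $t+1$. A standard monomial has at most $k$ exponents which are $\ge c_4$, since otherwise it would be divisible by the leading monomial of one of the relations above. The exponents of the $F_l$ are $O(p)$ and the others are $O(n)$. As $n\le p$, there are $O(p^tn^{k-t})$ such monomials.
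\end{proof}

\begin{proof}[Proof of Proposition \ref{Elim}]
Let $n=m+c_3$, and let $L$ be a large constant integer. If $2Ln>p$ we may take $P=z_1^p-z_1$. Otherwise Lemma \ref{dimW} gives $\dim W_{2Ln}\le c_5p^t(Ln)^{k-t}$, with $c_5$ independent of $L$. So for some $L\le j<2L$,
$$\dim W_{(j+1)n}-\dim W_{jn}\le\frac{c_5}{L}\,p^t(Ln)^{k-t}.$$
By \eqref{mult} we have $QW_{jn}\subset W_{(j+1)n}$. Since $\A$ is a domain, the left hand side above is the codimension of this subspace.

The polynomials $P$ of total degree less than $p$ in $\bY$ and at most $Ln$ in $\bz'$ form a space of dimension at least $p^t(Ln)^{k-t}/k!$. For each of them $P(\bF,\bz')\in W_{(j+1)n}$. If $L>c_5k!$, some non-zero $P$ therefore satisfies $P(\bF,\bz')\in QW_{jn}$. Evaluating at $\bb$ completes the proof.
\end{proof}

\section{A zero estimate: Proof of Proposition \ref{Zero}}\label{SecZero}

By Assumption 1, the points $\T\bF(X,\bb)$ form a tree of nested polydiscs in $\K^t$. We shall show that the degree of the reduction of $P$ drops by a factor of about $H/m$ at each level of this tree. The tool is a Wronskian argument in the spirit of Dyson's lemma \cite{Dy}, and it is here that we need degrees less than $p$.

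We call random variables $\xi_1,\xi_2,\dots$ with values in $\F$ \emph{$H$-spread} if each of them, conditionally on the preceding ones, is uniformly distributed on a set of $H$ elements.

\begin{lem}\label{Wronskian}
Let $\mathbb L$ be a field containing $\F$. Let $P\in\mathbb L[s_1,\dots,s_t,w_1,\dots,w_t]$ be non-zero, of degree at most $n<p$ in each $s_l$ and at most $m$ in each $w_l$. Let $\bxi=(\xi_1,\dots,\xi_t)$ be $H$-spread. There is an event $\Omega$, determined by $\bxi$ and of probability at least $1-tm/H$, on which $P(\bs,\bxi)$ is a non-zero polynomial, and its order $\nu$ at $\bs=\bxi$ satisfies
$$\ex(\nu\mathbf 1_\Omega)\le t\Big(m+\frac{(m+1)n}{H}\Big).$$
\end{lem}

\begin{proof}
Suppose first that $t=1$. At most $m$ values $b$ satisfy $P(s,b)=0$, and we let $\Omega$ be the event that $\xi_1$ is not one of them. For any other $b$, let $\nu(b)$ be the order of $P(s,b)$ at $s=b$.

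The coefficients of the powers of $w$ in $P$ span a subspace of $\mathbb L[s]$ of dimension at most $m+1$, which contains every $P(s,b)$. It has a basis of monic polynomials with distinct degrees $n_i<p$. The Wronskian of this basis has leading coefficient $\pm\prod_{i<j}(n_j-n_i)\ne0$, and degree at most $(m+1)n$. Computing it in a basis that contains $P(s,b)$, we see that it vanishes to order at least $\nu(b)-m$ at $b$. Hence
$$\sum_b\max(\nu(b)-m,0)\le(m+1)n,$$
which proves the case $t=1$.

In general, apply this case to $(s_1,w_1)$ over the field of rational functions in the other variables. If $\nu_1$ is the resulting order, the coefficient of $(s_1-\xi_1)^{\nu_1}$ in $P|_{w_1=\xi_1}$ is a non-zero polynomial in the other variables, with the same bounds on its degrees. Repeat the argument with this polynomial, conditionally on $\xi_1$, and so on. If all $t$ steps succeed, then $\prod_l(s_l-\xi_l)^{\nu_l}$ has a non-zero coefficient in $P(\bs,\bxi)$. So $\nu\le\nu_1+\dots+\nu_t$, and the lemma follows.
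\end{proof}

\begin{proof}[Proof of Proposition \ref{Zero}]
The map $\bz'\mapsto(w_1,\dots,w_{k-t})$ is a polynomial automorphism whose inverse has bounded degree. We use it, together with $\T$, to change variables in $P$. This preserves the total degree in $\bY$ and multiplies $m$ by $O(1)$, and we keep the names $P$ and $m$. We may assume that $m\le H$.

Choose $\bb\in B$ uniformly at random and put $\xi_j=w_j(\bb)$. These variables are $H$-spread. We must bound the probability that
\begin{equation}\label{vanish}
P(\T\bF(X,\bb),\xi_1,\dots,\xi_{k-t})=0.
\end{equation}
For $0\le i<\kappa$, let $\bxi_i=(\xi_{it+1},\dots,\xi_{it+t})$ and
$$P_i=P\Big(\sum_{j\le it}\xi_j\tau^j\bv_j+\sum_{l=1}^ts_l\tau^{it+l}\bv_{it+l},\ \xi_1,\dots,\xi_{it},w_{it+1},\dots,w_{k-t}\Big).$$
This is a polynomial over $\K$ in $\bs$ and the remaining $w_j$. It is determined by $\xi_1,\dots,\xi_{it}$, and $P_0\ne0$.

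The \emph{valuation} of a polynomial over $\K$ is the least $\tau$-adic valuation of its coefficients. If $P_i\ne0$, we multiply it by a power of $\tau$ so that its valuation is $0$. We then let $\overline P_i$ be its reduction modulo $\tau$, and $d_i<p$ the total degree of $\overline P_i$ in $\bs$.

We define events $\Omega_0\supset\dots\supset\Omega_{\kappa-1}$, with $P_i\ne0$ on $\Omega_i$, starting from the sure event $\Omega_0$. Let $i\le\kappa-2$, and condition on values of $\xi_1,\dots,\xi_{it}$ for which $\Omega_i$ holds. Apply Lemma \ref{Wronskian} to $\overline P_i$ and $\bxi_i$, over the field $\F(w_j:j>it+t)$. This defines $\Omega_{i+1}$, and an order $\nu$ on it. We claim that on $\Omega_{i+1}$,
\begin{equation}\label{drop}
P_{i+1}\ne0\qquad\text{and}\qquad d_{i+1}\le2t\nu.
\end{equation}

To see this, replace $(w_{it+1},\dots,w_{it+t})$ by $\bxi_i$ and $\bs$ by $\bxi_i+\bs$ in $P_i$. Write the result as $\sum_nU_n(\bs)$, with $U_n$ homogeneous of degree $n$ in $\bs$. Every $U_n$ has non-negative valuation, and $U_\nu$ has valuation $0$. Up to a non-zero scalar, $P_{i+1}=\sum_nU_n(\mathsf C\bs)$, where the matrix $\mathsf C$ expresses the basis of $\Lambda_{i+1}$ in that of $\Lambda_i$. By \eqref{lattices}, the matrices $\tau^{-1}\mathsf C$ and $\tau^{2t}\mathsf C^{-1}$ have entries in $\cO$. So $U_n(\mathsf C\bs)$ has valuation at least $n$, while $U_\nu(\mathsf C\bs)$ has valuation at most $2t\nu$. The terms with $n>2t\nu$ therefore disappear in $\overline P_{i+1}$, which proves \eqref{drop}.

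By \eqref{drop} and Lemma \ref{Wronskian},
$$\ex(d_{i+1}\mathbf 1_{\Omega_{i+1}})\ll m+\frac mH\,\ex(d_i\mathbf 1_{\Omega_i}).$$
Since $d_0<p$ and $m\le H$, we get
\begin{equation}\label{lastdegree}
\ex(d_{\kappa-1}\mathbf 1_{\Omega_{\kappa-1}})\ll m+p(m/H)^{\kappa-1}.
\end{equation}
Moreover, $\Omega_{\kappa-1}$ fails with probability $O(m/H)$.

The last polynomial $P_{\kappa-1}$ involves only $\bs$. The error term in Assumption 1 lies in $\tau^{k+1}\cO^t\subset\tau\Lambda_{\kappa-1}$. Hence, on $\Omega_{\kappa-1}$, equation \eqref{vanish} implies that $\overline P_{\kappa-1}(\bxi_{\kappa-1})=0$. Substituting one variable at a time, we see that this has conditional probability at most $td_{\kappa-1}/H$. The proposition now follows from \eqref{lastdegree}.
\end{proof}

\section{The curves attached to mixed character sums}\label{SecCurves}

Let $D$ be as in Theorem \ref{Main}, and put $r=\deg D$ and $t=r+s\le2d$. Let $\G=\G_a^r\times\G_m^s\subset\mathbb A^t$. We write its group law multiplicatively, with identity $\mathbf 1$. Put
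$$\bG(X)=\Big(\frac1D,\frac XD,\dots,\frac{X^{r-1}}D,\pi_1,\dots,\pi_s\Big)\in\G(\F(X)).$$
The functions \eqref{family} are exactly the $\eta(\bG(n))e(g(n))$, where $\eta$ is a non-trivial character of $\G(\F)$.

Let $\kappa\ge3$, $k=\kappa t$, $J=k+2d$ and $J_j=J+j-1$. For $1\le j\le k$, let $\bh_j$ be a vector of $J_j$ integers in $[1,\sqrt p]$. For $I\subset\{1,\dots,J_j\}$, let $h_{j,I}$ be the sum of its coordinates with index in $I$. We define
\begin{equation}\label{defF}
\Phi_j(X)=\prod_I\bG(X+h_{j,I})^{(-1)^{J_j-|I|}},\qquad\bF(X,\bz)=\prod_{j=1}^k\Phi_j(X+z_j),
\end{equation}
and $E_0=\prod_{j,I}D(X+z_j+h_{j,I})$. In this section $p$ is large in terms of $d$ and $\kappa$.

\begin{lem}\label{A1}
The map $\bF$ satisfies Assumption 1, with $n_0$ depending only on $d$ and $\kappa$.
\end{lem}

\begin{proof}
Let
$$\sigma_n(\bz)=\sum_{j,I}(-1)^{J_j-|I|}(z_j+h_{j,I})^n.$$
The contribution of $j$ is a finite difference of order $J_j$ of $z_j^n$. It is zero if $n<J_j$ and constant if $n=J_j$. If $n=J_j+1$ it is linear, and its leading coefficient is $n!$ times the product of the coordinates of $\bh_j$, which is non-zero in $\F$. So $\sigma_n=0$ for $n<J$, $\sigma_J$ is constant, and the polynomials $w_j=\sigma_{J+j}$ have the required triangular form.

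Let $\bom=(\omega_1,\dots,\omega_t)$, where $\omega_l=G_l'$ for $l\le r$ and $\omega_l=G_l'/G_l$ for $l>r$. Let $\bom^{[n]}$ be its $n$-th Hasse derivative, so that $\bom^{[n]}=O(\tau^{n+1})$. By Taylor's formula, $\sum_{n\ge J}\sigma_n\omega_l^{[n]}$ equals $\partial_XF_l$ for $l\le r$, and equals $\partial_XF_l/F_l$ for $l>r$. Since $\bF=\mathbf 1+O(\tau)$ and $p>J$, we first deduce that $\bF=\mathbf 1+O(\tau^J)$. Hence $\partial_X\bF=\sum_{n\ge J}\sigma_n\bom^{[n]}+O(\tau^{2J+1})$. As $p>2J$, we may integrate this to get
\begin{equation}\label{expansion}
\bF=\mathbf 1+\sum_{n=J}^{2J-1}\frac{\sigma_n}{n}\,\bom^{[n-1]}+O(\tau^{2J}),
\end{equation}
where the addition is that of $\mathbb A^t$.

The $\omega_l$ are linearly independent over $\F$. Indeed, taking residues shows that a relation cannot involve the $\pi_i'/\pi_i$, and $(f/D)'\ne0$ if $f\ne0$ and $\deg f<r<p$. Each $D^2\omega_l$ is a polynomial of degree less than $2r$. So there is a matrix $\mathsf M\in\mathrm{GL}_t(\F)$ such that the $l$-th coordinate of $\mathsf M\bom$ has leading term $\tau^{a_l}$, with $1\le a_1<\dots<a_t\le2d$. Put $\mathsf B=\mathrm{diag}(\tau^{-a_l})\mathsf M$. Then $\tau^{-n}\mathsf B\bom^{[n]}$ lies in $\cO^t$, and its $l$-th coordinate is congruent modulo $\tau$ to
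$$\binom{-a_l}{n}=\frac{(-1)^n}{n!}\,a_l(a_l+1)\cdots(a_l+n-1).$$
For $t$ consecutive values of $n<2J$, the determinant of these numbers is a non-zero multiple of the Vandermonde determinant of the $a_l$. So the corresponding vectors form a basis of $\cO^t$. We now set
$$\bv_j=\frac{\tau^{1-J-j}}{J+j}\,\mathsf B\bom^{[J+j-1]},\qquad\T\bY=\tau^{1-J}\mathsf B\Big(\bY-\mathbf 1-\frac{\sigma_J}{J}\bom^{[J-1]}\Big).$$
The error term in \eqref{expansion} contributes $O(\tau^{J+1-2d})=O(\tau^{k+1})$ to $\T\bF$. The terms with $n>J+k$ also contribute $O(\tau^{k+1})$. This gives Assumption 1.
\end{proof}

For the second assumption we use Weil's bound in the following form (see \cite[Sommes trigonom\'etriques, \S3]{De}). Let $\psi$ be a non-trivial additive character of $\Fq$, let $\chi$ be a multiplicative character of order $q-1$, and let $f_1,f_2\in\Fq(z)$ with $f_2\ne0$. Suppose that $f_1$ has a pole of order prime to $p$, or that $f_2$ has a zero or pole of order not divisible by $q-1$. Then $\sum_z\psi(f_1(z))\chi(f_2(z))\ll\sqrt q$. The implied constant depends only on $\deg f_1$ and on the number of distinct zeros and poles of $f_2$.

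\begin{lem}\label{A2}
The map $\bF$ satisfies Assumption 2.
\end{lem}

\begin{proof}
In this proof $q$ tends to infinity through powers of $p$, and constants may depend on $p$. The Jacobian of the equations of $\V$ with respect to $z_1,\dots,z_t$ is $\pm(E/E_0^{2t+1})(X^p,\bz)$, which does not vanish on $\V$. So $\V$ is smooth of relative dimension $k-t$ over the $X$-line. It is non-empty by Lemma \ref{A1} and the beginning of section \ref{SecKey}. By the Lang--Weil theorem \cite{LW}, a geometrically irreducible variety of dimension $n$ over $\Fq$ has $(1+o(1))q^n$ points. It therefore suffices to prove that
\begin{equation}\label{count}
|\V(\Fq)|\le(1+o(1))q^{k-t+1}.
\end{equation}

Raising the coordinates to the power $p$ is an endomorphism $\mathrm{Fr}$ of $\G$. The equations of $\V$ read $\prod_j\Psi_j(x,z_j)=\mathbf 1$, where
$$\Psi_j(x,z)=\mathrm{Fr}(\Phi_j(x+z))\,\Phi_j(x^p+z)^{-1}.$$
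Let $Z$ be the finite set of all $\zeta-h_{j,I}$ with $D(\zeta)=0$. The $O(1)$ values of $x$ with $x^p-x\in Z-Z$ contribute $O(q^{k-t})$ points. Fix any other $x\in\Fq$. The two factors of $\Psi_j(x,z)$ then have no common finite singularity in $z$.

Let $\eta$ be a non-trivial character of $\G(\Fq)$, and write $\eta\circ\bG=\psi(f/D)\prod_i\chi_i(\pi_i)$ with $f\in\Fq[X]$ and $\deg f<r$. Call a root of $D$ \emph{ramified} if it is a pole of $f/D$, or a root of some $\pi_i$ with $\chi_i\ne1$. There are between $1$ and $d$ ramified roots. As $p$ is large, there is one of them, say $\zeta$, such that $\zeta+h$ is not a ramified root for any integer $1\le h\le2J\sqrt p$.

Now write $\eta(\Psi_j(x,z))=\psi(f_1(z))\chi(f_2(z))$. At $z=\zeta-x^p$, only the factor of $\Phi_j(x^p+z)$ with $I=\emptyset$ is ramified. So at this point $f_1$ has a pole of order at most $d<p$, or the order of $f_2$ is not divisible by $q-1$. Weil's bound gives $\sum_z\eta(\Psi_j(x,z))\ll\sqrt q$ for every $j$. By orthogonality, the fibre of $\V(\Fq)$ above $x$ has at most
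$$\frac{q^k}{(q-1)^t}+O(q^{k/2})$$
points. Since $k\ge3t$ we have $k/2<k-t$, and \eqref{count} follows.
\end{proof}

\section{From character sums to incidences: Proof of Theorem \ref{Main}}\label{SecMain}

We keep the notation of section \ref{SecCurves}, with
$$\kappa=3+\lceil2/\eps\rceil,\qquad\delta=\frac{\eps}{20}\,2^{-4d\kappa-2d}.$$
Thus $2^{J+k+1}\delta\le\eps/10$. Constants now depend on $d$ and $\eps$, and $\ex$ denotes an average. Let $A$ be the exceptional set in Theorem \ref{Main}, and suppose that
\begin{equation}\label{contra}
|A|>p^{1+\eps}/H.
\end{equation}
In particular $H>p^\eps$ and $|A|>p^\eps$.

\subsection{Differencing}
By completion, $\M(\ph;x,H)\ll(\log p)\sup_{\vartheta\in\mathbb R}|\sum_{n=1}^H\ph(x+n)e(\vartheta n)|$. The family $\mathcal F_D$ is stable under linear twists. So for each $x\in A$ there is a $\ph_x\in\mathcal F_D$, with associated character $\eta_x$, such that
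\begin{equation}\label{big}
\Big|\frac1H\sum_{n=1}^H\ph_x(x+n)\Big|\ge p^{-2\delta}.
\end{equation}

Let $H_0=\lfloor\sqrt H\rfloor$. Let $\gamma$ be a function supported on $[1,H]$ and bounded by $1$, and put $\nabla_h\gamma(n)=\gamma(n+h)\overline{\gamma(n)}$. Van der Corput's inequality gives
$$\Big|\frac1H\sum_n\gamma(n)\Big|^2\le\frac2{H_0}+4\,\ex_{1\le h\le H_0}\Big|\frac1H\sum_n\nabla_h\gamma(n)\Big|.$$
Let $\nabla_{\bh_j}$ be the composition of the operators $\nabla_h$ over the coordinates $h$ of $\bh_j$. Iterating with the Cauchy--Schwarz inequality, we get
$$\Big|\frac1H\sum_n\gamma(n)\Big|^{2^{J_j}}\ll\frac1{H_0}+\ex_{\bh_j\in[1,H_0]^{J_j}}\Big|\frac1H\sum_n\nabla_{\bh_j}\gamma(n)\Big|.$$
We apply this to $\gamma(n)=\mathbf 1_{[1,H]}(n)\ph_x(x+n)$. By \eqref{big}, the term $1/H_0\ll p^{-\eps/2}$ is negligible. Since $J_j>d$, the real polynomial phase disappears, and
$$\nabla_{\bh_j}\gamma(n)=\nabla_{\bh_j}\mathbf 1_{[1,H]}(n)\,\eta_x(\Phi_j(x+n)).$$
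Here and below, a term is taken to be $0$ if one of the values of $D$ involved in it vanishes.

Multiply these $k$ inequalities together and average over $x\in A$. As $\sum_j2^{J_j}<2^{J+k}$, we find vectors $\bh_1,\dots,\bh_k$, independent of $x$, for which the map \eqref{defF} satisfies
\begin{equation}\label{Xi}
\Xi:=\ex_{x\in A}\big|\ex_{\bb\in B}\,\Gamma(\bb)\,\eta_x(\bF(x,\bb))\big|\gg p^{-\eps/10}.
\end{equation}
Here $B=\{1,\dots,H\}^k$, and $\Gamma(\bb)\in\{0,1\}$ does not depend on $x$.

\subsection{Passing to level sets}
Extend $\eta_x$ by zero to $\F^t$, and write $y_+=\max(y,0)$. By \eqref{Xi}, there are complex numbers $c_x$ of modulus $1$ such that $\ex_\bb|\ex_xc_x\eta_x(\bF(x,\bb))|\ge\Xi$. After multiplying all the $c_x$ by a suitable fourth root of unity, the functions $g_x=\mathrm{Re}(c_x\eta_x)$ satisfy
$$\ex_\bb\big(\ex_xg_x(\bF(x,\bb))\big)_+\ge\Xi/4.$$
For $\lambda\in[-1,1]$, let $\alpha_\lambda(\bb)$ and $\beta_\lambda$ be the quantities of Theorem \ref{Inc} for the sets $S_x=\{\by\in\F^t:g_x(\by)>\lambda\}$. Each $g_x$ has mean zero on $\F^t$, and $E_0(X,\bb)$ has $O(1)$ roots. Hence
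$$\int_{-1}^1\big(\alpha_\lambda(\bb)-\beta_\lambda\big)\,d\lambda=\ex_xg_x(\bF(x,\bb))+O(1/|A|).$$
As $|A|>p^\eps$, there is a $\lambda$ for which $\ex_\bb(\alpha_\lambda(\bb)-\beta_\lambda)_+\ge\Xi/10$. Put $\theta=\Xi/20$. Then $\alpha_\lambda(\bb)\ge\beta_\lambda+\theta$ for a proportion at least $\theta$ of the $\bb\in B$.

By Lemmas \ref{A1} and \ref{A2} we may apply Theorem \ref{Inc}. By \eqref{contra} and \eqref{Xi} we have $\rho\ll p^{-4\eps/5}$, and our choice of $\kappa$ gives $p\rho^{\kappa-2}\ll1$. Therefore
$$p^{-\eps/10}\ll\theta\ll\rho+p\rho^{\kappa-1}\ll p^{-4\eps/5}.$$
This is false for large $p$. So \eqref{contra} cannot hold, and Theorem \ref{Main} is proved. \qed

\section{Applications: Proof of Corollaries \ref{Waring} and \ref{Fourier}}\label{SecApp}

\begin{proof}[Proof of Corollary \ref{Waring}]
Apply Theorem \ref{Main} with $D=X^r$, and let $x$ be non-exceptional. We detect the congruences with the characters of $\F^\times\times\F^r$. The trivial character contributes $(H+O(1))^\ell/(p^r(p-1))$. Every other character gives the $\ell$-th power of a sum of an element of $\mathcal F_D$ over $(x,x+H]$, so together they contribute at most $H^\ell p^{-\delta\ell}$. It suffices to take $\ell=\lceil(r+2)/\delta\rceil$.
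\end{proof}

\begin{proof}[Proof of Corollary \ref{Fourier}]
Apply Theorem \ref{Main}, with $\eps/2$ in place of $\eps$, to every power of two $H\in[p^\eps,p]$. We discard $a$ if $-a$ or $-a-H-1$ is congruent modulo $p$ to an exceptional value for one of these $H$. This removes at most $4p^{1-\eps/2}$ elements. For $I=[n_1,n_2)$ we have
$$\sum_{n\in I}\widehat\ph(n)e_p(an)=\frac1{\sqrt p}\sum_{|h|<p/2}\ph(h-a)\sum_{n\in I}e_p(nh).$$
The inner sum has modulus at most $\min(|I|,p/|h|)$. So the terms with $|h|\le p^\eps$ contribute $O(\sqrt p\log(1+|I|p^{\eps-1}))$.

For the other $h$, the inner sum equals $(e_p(n_2h)-e_p(n_1h))/(e_p(h)-1)$. We split these $h$ into the ranges $H/2<\pm h\le H$. On each range, the function $1/(e_p(h)-1)$ has supremum and total variation $O(p/H)$. By our choice of $a$, the partial sums of $\ph(h-a)e_p(n_ih)$ on this range are $O(Hp^{-\delta})$. By partial summation, all the ranges together contribute $O(p^{1/2-\delta}\log p)$. Replacing $\delta$ by $\delta/2$ completes the proof.
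\end{proof}

\end{document}
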